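\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\tplus}{t^{+}_{\textsc{mix}}}
\newcommand{\tv}{{\textsc{tv}}}
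\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Relaxation in the ordered random field Ising model]{The Huse--Fisher law for relaxation in the ordered phase of the random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Glauber dynamics for the random field Ising model on $\Z^d$, $d\geq 3$, at low temperature and weak Gaussian disorder, where the model is ordered. Huse and Fisher predicted in 1987 that the averaged spin autocorrelation in the plus phase decays like $\exp(-k(\log t)^{(d-2)/(d-1)})$.

We prove this prediction, with upper and lower bounds on $k$ that agree up to a factor depending only on $d$. On a box of side $n$ with plus boundary, we show that mixing from the all-plus state takes time $\exp(\Theta((\log n)^{(d-1)/(d-2)}))$, so an arbitrarily weak random field rules out polynomial mixing. For random ferromagnetic couplings at low temperature, we prove the predicted power-law upper bound on the autocorrelation for all $d\geq3$.
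\end{abstract}

\maketitle

\section{Introduction}

The random field Ising model (RFIM) is the Ising ferromagnet with an independent random external field at every site. It is the basic example of a phase transition in the presence of quenched disorder. At inverse temperature $\beta$ and disorder strength $\epsilon$, a configuration $\sigma$ of $\pm1$ spins has weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+\beta\epsilon\sum_x h_x\sigma_x)$, where the $h_x$ are i.i.d.\ standard Gaussians. We write $\P$ and $\E$ for the law of the disorder and its expectation.

The existence of an ordered phase on $\Z^d$ was settled along the lines predicted by Imry and Ma~\cite{IM}. There is none for $d=2$~\cite{AW}. For $d\geq3$, long-range order survives weak disorder at low temperature~\cite{Im,BK}. Ding and Zhuang~\cite{DZ} found a short proof of this, and it was extended in~\cite{DLX} to every temperature below the critical one of the pure model.

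Here we ask how fast the ordered phase relaxes. Let $\mu$ be the plus phase and let $(P_t)$ be the semigroup of the heat-bath Glauber dynamics on $\Z^d$. Define
\[
\cC(t)=\Cov_\mu(\sigma_0,P_t\sigma_0)\,,\qquad \cM(t)=P_t\sigma_0(+)-\mu(\sigma_0)\,.
\]
These are the equilibrium autocorrelation and the excess magnetization from the all-plus start. Both depend on the disorder, and $0\leq\cC(t)\leq2\cM(t)$.

Huse and Fisher~\cite{HF} argued that $\E\,\cC(t)$ is governed by rare regions. With probability about $\exp(-R^{d-2}/\epsilon^2)$, the field in a region of diameter $R$ offsets the surface energy of a minus droplet. Such a droplet appears and disappears on the time scale $\exp(\beta R^{d-1})$. This led them to predict
\begin{equation}\label{eq:HF}
\E\,\cC(t)\approx\exp\big(-k(\log t)^{\alpha}\big)\,,\qquad \alpha:=\frac{d-2}{d-1}\,.
\end{equation}
When the couplings are random and there is no field, they predicted a power law.

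Rigorous work on these dynamics has mostly concerned the unordered regime. Cesi, Maes and Martinelli~\cite{CMM} analyzed the Griffiths phase of disordered magnets. El Alaoui, Eldan, Gheissari and Piana~\cite{EEGP} proved algebraic relaxation for the RFIM under an averaged weak spatial mixing condition, which excludes long-range order. In the ordered phase, Wouts~\cite{Wo} treated random couplings. He obtained power-law lower bounds for $d\geq2$, and an upper bound for $d=2$. We know of no earlier proof of either half of~\eqref{eq:HF}.

\begin{figure}[t]
\begin{tabular}{lll}
\toprule
Disorder & Averaged autocorrelation & Mixing from all-plus\\
\midrule
Random field & $\exp(-\Theta((\log t)^{\frac{d-2}{d-1}}))$ & $\exp(\Theta((\log n)^{\frac{d-1}{d-2}}))$\\[4pt]
Random couplings & at most $t^{-c}$ & at most $n^{C}$\\
\bottomrule
\end{tabular}
\caption{The bounds of Theorems~\ref{thm:1}--\ref{thm:3} for $d\geq3$. The last column refers to the box $\Lambda_n$ with plus boundary.}\label{fig:results}
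\end{figure}

Our censored sweep is adapted from the work of Gheissari and Lubetzky~\cite{GL} on boundary conditions for the critical planar Potts model. They showed that boundary conditions which leave two phases in competition create a bottleneck of surface order. When one phase is preferred, they use censoring to move a front across the box, and each step costs only the exponential of a cut-width. In the RFIM the disorder takes over the role of the boundary condition. It restores the competition in rare regions, and the cut-widths that arise in a censored sweep are set by the sizes of these same regions. The two mechanisms therefore give matching bounds (see Figure~\ref{fig:results}).

Throughout, $d\geq3$ and $\Lambda_n=\{-n,\ldots,n\}^d$. The positive constants $c,C$ depend only on $d$ and may change from line to line. We let $\tplus(n)$ be the first time at which the dynamics in $\Lambda_n$ with plus boundary, started from all-plus, is within $1/4$ of equilibrium in total variation.

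\begin{maintheorem}[Random field, infinite volume]\label{thm:1}
There exist $\beta_0(d),\epsilon_0(d)>0$ such that for all $\beta\geq\beta_0$, $0<\epsilon\leq\epsilon_0$ and $t\geq t_0(d,\beta,\epsilon)$,
\[
\exp\Big[-\frac{C}{\epsilon^2}\Big(\frac{\log t}{\beta}\Big)^{\alpha}\Big]\leq \E\,\cC(t)\leq 2\,\E\,\cM(t)\leq \exp\Big[-\frac{c}{\epsilon^2}\Big(\frac{\log t}{\beta}\Big)^{\alpha}\Big]\,.
\]
In contrast, for almost every $h$ we have $\cC(t)\leq2\cM(t)\leq t^{-c}$ for all large $t$.
\end{maintheorem}

\begin{maintheorem}[Random field, plus boundary]\label{thm:2}
Let $\beta\geq\beta_0$ and $0<\epsilon\leq\epsilon_0$. With $\P$-probability tending to $1$ as $n\to\infty$,
\[
c\beta\,(\epsilon^2\log n)^{\frac{d-1}{d-2}}\leq\log\tplus(n)\leq C\beta\,(\epsilon^2\log n)^{\frac{d-1}{d-2}}\,.
\]
In particular, $\tplus(n)=n^{\Theta(\log n)}$ for $d=3$.
\end{maintheorem}

\begin{maintheorem}[Random couplings]\label{thm:3}
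There exists $q_0(d)>0$ such that the following holds. Consider the Ising model with no field and i.i.d.\ couplings $J_e\in[0,1]$, and suppose that $q:=\E e^{-2\beta J_e}\leq q_0$. Let $\theta=\beta^{-1}\log(1/q)$. Then for all large $t$,
\[
\E\,\cC(t)\leq2\,\E\,\cM(t)\leq t^{-c\theta}\,,
\]
and $\tplus(n)\leq n^{C/\theta}$ with $\P$-probability tending to $1$.
\end{maintheorem}

Theorem~\ref{thm:3} covers weak bond dilution at low temperature. It gives, for $d\geq3$, the upper bound that complements the lower bounds of~\cite{Wo}.

\begin{remark}
Without disorder, the mixing time under plus boundary is expected to be polynomial in $n$ even from the worst start. Ganguly and Gheissari~\cite{GG} recently proved this for $d=2$. Theorem~\ref{thm:2} shows that for $d\geq3$ it fails for every small $\epsilon>0$, already from the all-plus start.
\end{remark}

\begin{remark}
Our results require large $\beta$, and do not cover the whole ordered regime of~\cite{DLX}. We determine the exponent $\alpha$ and the order of $k$ in~\eqref{eq:HF}, but we do not prove that $-(\log t)^{-\alpha}\log\E\,\cC(t)$ converges. Nor do we determine the order of the worst-start mixing time.
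\end{remark}

\begin{remark}
Several other ingredients are borrowed. The joint flip of spins and fields is due to Ding and Zhuang~\cite{DZ}, and the coarse-graining in Lemma~\ref{lem:chain} follows Fisher, Fr\"ohlich and Spencer~\cite{FFS}. Exchanging two samples on a disagreement cluster goes back to van den Berg~\cite{vdB}, and encoding a canonical path by a complementary configuration to Jerrum and Sinclair~\cite{JS}. Weak Poincar\'e inequalities~\cite{RW} were combined with a sequence of warm starts in~\cite{EEGP,HMRW}. See also~\cite{GS} for a recent use of equilibrium disagreements in low-temperature sampling.
\end{remark}

\section{Preliminaries}

\subsection{The disordered Ising model}
We treat both kinds of disorder together. Fix couplings $J_e\in[0,1]$, a field $h$, and $\beta\geq1$. The RFIM has $J\equiv1$, and the model of Theorem~\ref{thm:3} has $\epsilon=0$.

\subsubsection*{Gibbs measures}
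Let $\partial U$ denote the edge boundary of $U\subset\Z^d$, and let $A(\sigma)=\{x:\sigma_x=-1\}$. For finite $V$, let $\Omega_V=\{\sigma:A(\sigma)\subset V\}$. The measure with plus boundary is
\[
\mu_V(\sigma)=\frac1{Z_V(h)}\exp\Big(-2\beta\sum_{e\in\partial A(\sigma)}J_e+\beta\epsilon\sum_{x\in V}h_x\sigma_x\Big)\,,\qquad\sigma\in\Omega_V\,.
\]
We write $\mu_V^h$ when the field needs to be displayed. By the FKG inequality, $\mu_V$ decreases stochastically to the plus phase $\mu$ as $V\uparrow\Z^d$. We write $\sigma^U$ and $h^U$ for $\sigma$ and $h$ with their signs reversed on $U$. We call $V$ \emph{admissible} if it is finite and $\Z^d\setminus V$ is connected.

\subsubsection*{Cuts and contours}
Two edges are \emph{adjacent} if they have endpoints at $\ell^\infty$-distance at most $1$. Connectedness of edge sets refers to this relation, whereas sets of sites carry the usual nearest-neighbor connectivity. A \emph{cut} is an edge set $\Gamma=\partial U$ with $U$ finite. It determines $U$, which we call its \emph{interior} $I(\Gamma)$. The \emph{contours} of $\sigma$ are the components of $\partial A(\sigma)$.

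\begin{fact}\label{fact:cuts}
\leavevmode
\begin{enumerate}
\item[(a)] Every component of a cut is a cut. A disjoint union of cuts is a cut, and its interior is the symmetric difference of their interiors.
\item[(b)] Every cut satisfies $|I(\Gamma)|\leq|\Gamma|^{d/(d-1)}$. If $\Gamma$ is connected, then $I(\Gamma)$ has $\ell^\infty$-diameter at most $2|\Gamma|$, and each of its sites is joined to $\Gamma$ by a path of at most $2|\Gamma|$ edges.
\item[(c)] At most $e^{Cn}$ connected sets of $n$ edges pass through a given site.
\item[(d)] A finite connected set of sites $S$ lies in the interior of some component of $\partial S$.
\end{enumerate}
\end{fact}

\begin{proof}
A finite edge set is a cut if and only if it meets every unit square in an even number of edges. The edges of a square are pairwise adjacent, and (a) follows. For (b), use the Loomis--Whitney inequality and the fact that $I(\Gamma)$ lies in the smallest box containing $\Gamma$. Item (c) is the usual bound on lattice animals. For (d), the indicator of the interior of each component of $\partial S$ is constant on $S$, and by (a) the sum of these indicators is odd on $S$.
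\end{proof}

\subsubsection*{Exchanging two samples}
Let $\sigma\in\Omega_V$, $\sigma'\in\Omega_{V'}$ and $D=\{x:\sigma_x\neq\sigma'_x\}$. For $F\subset D\cap V\cap V'$, flipping both configurations on $F$ exchanges their spins there. This preserves the total field energy. It also preserves the total energy of every edge, except for the edges between $F$ and $D\setminus F$. If $e(F,D\setminus F)$ denotes the number of these edges, then
\begin{equation}\label{eq:swap}
\bigg|\log\frac{\mu_V(\sigma)\,\mu_{V'}(\sigma')}{\mu_V(\sigma^F)\,\mu_{V'}((\sigma')^F)}\bigg|\leq4\beta\,e(F,D\setminus F)\,.
\end{equation}

\subsection{Markov chain mixing times}

\subsubsection*{Glauber dynamics}
Each site of $V$ has a rate-one Poisson clock. When it rings, the spin is resampled from $\mu_V$ given all other spins. Denote the semigroup by $P_t^V$ and the Dirichlet form by $\cE_V$. Either value of a spin in $V$ has conditional probability at least
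\[
\kappa_V:=\tfrac12\exp\big(-4d\beta-2\beta\epsilon\max_{x\in V}|h_x|\big)\,.
\]
With $\nabla_xf(\sigma)=f(\sigma^{\{x\}})-f(\sigma)$, it follows that
\begin{equation}\label{eq:dirichlet}
\cE_V(f)\geq\frac{\kappa_V}2\sum_{x\in V}\mu_V\big((\nabla_xf)^2\big)\,.
\end{equation}
The dynamics on $\Z^d$ is built from the same clocks and is reversible for $\mu$. Hence $\cC(2t)=\Var_\mu(P_t\sigma_0)$, which is non-increasing in $t$.

\subsubsection*{Monotonicity and censoring}
The dynamics is monotone in the initial state and in the boundary condition. Thus $P_t\sigma_0(\sigma)\leq P_t\sigma_0(+)\leq P_t^V\sigma_0(+)$ for every $\sigma$ and $V$. In particular,
\[
\cC(t)=\mu\big[(1+\sigma_0)(P_t\sigma_0-\mu(\sigma_0))\big]\leq2\cM(t)\,.
\]
We use the censoring inequality in the following form.

\begin{theorem}[\cite{PW}; see~\cite{MT} for continuous time]\label{thm:censor}
Let $0=t_0<\dots<t_k=t$ and $V_1,\dots,V_k\subset V$ be deterministic. Start the dynamics in $V$ from all-plus, and during $[t_{j-1},t_j)$ keep only the updates in $V_j$. The law $\nu$ of this process at time $t$ satisfies $\|P_t^V(+,\cdot)-\mu_V\|_\tv\leq\|\nu-\mu_V\|_\tv$.
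\end{theorem}

\section{Consequences of the Peierls argument}

\subsection{Families of contours}
We need a Peierls bound for cuts that may be disconnected, provided that they can be connected at a proportional cost. Let $K=K(d)\geq6$ be an integer, large enough for the deterministic Lemma~\ref{lem:volume} below.

\begin{definition}
For $x\in\Z^d$ and real $m\geq1$, let $\cF(x,m)$ be the family of cuts $\Gamma$ with $|\Gamma|\geq m$ that are contained in a connected set of at most $K|\Gamma|$ edges passing through $x$. Let $\cL(x,m)$ be the event that $\partial A(\sigma)$ contains a member of $\cF(x,m)$.
\end{definition}

\begin{proposition}\label{prop:peierls}
Let $V$ be admissible, $x\in\Z^d$ and $m\geq1$. For the RFIM with $\beta\geq\beta_0(d)$ and $0<\epsilon\leq\epsilon_0(d)$,
\begin{equation}\label{eq:peierls-field}
\P\big(\mu_V(\cL(x,m))>e^{-\beta m/2}\big)\leq C\exp(-cm^\alpha/\epsilon^2)\,.
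\end{equation}
For random couplings with $q\leq q_0(d)$,
\begin{equation}\label{eq:peierls-bond}
\E\,\mu_V(\cL(x,m))\leq q^{m/2}\,.
\end{equation}
\end{proposition}

Fix $V$ and, following~\cite{DZ}, set $\Delta_U=\beta^{-1}\log(Z_V(h^U)/Z_V(h))$ for finite $U\subset\Z^d$. Condition on the field outside $S=U\triangle U'$. Then $\Delta_U-\Delta_{U'}$ is an odd function of $(h_x)_{x\in S}$, with partial derivatives bounded by $2\epsilon$. Gaussian concentration gives, for $a>0$,
\begin{equation}\label{eq:subgaussian}
\P(\Delta_U-\Delta_{U'}>a)\leq\exp\Big(-\frac{a^2}{8\epsilon^2|U\triangle U'|}\Big)\,.
\end{equation}

\begin{lemma}\label{lem:chain}
Let $\cU_n$ be the family of finite sets $U$ such that $\partial U$ lies in a connected set of at most $n$ edges passing through $x$. If $0<\delta\leq1$ and $\epsilon\leq c\delta$, then
\[
\P\Big(\max_{U\in\cU_n}\Delta_U>\delta n\Big)\leq C\exp(-c\delta^2n^\alpha/\epsilon^2)\,.
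\]
\end{lemma}

\begin{proof}
We use the discrete Poincar\'e inequality in a box $Q$ with sides between $\ell$ and $2\ell$:
\begin{equation}\label{eq:box}
\min(|Q\cap U|,|Q\setminus U|)\leq C\ell\cdot\#\{\text{edges of }\partial U\text{ inside }Q\}\,.
\end{equation}
For each $k\geq0$, fix a tiling of $\Z^d$ by cubes of side $2^k$. For $U\in\cU_n$, let $U_k$ be the union of the cubes that have at least half of their sites in $U$. Then $U_0=U$. Summing~\eqref{eq:box} over the cubes gives $|U\triangle U_k|\leq C2^kn$, and so
\begin{equation}\label{eq:increment}
|U_k\triangle U_{k+1}|\leq C2^kn\,.
\end{equation}

A \emph{face} of $U_k$ is a pair of neighboring cubes exactly one of which lies in $U_k$. Both $U$ and its complement fill at least a quarter of such a pair. By~\eqref{eq:box}, the pair contains at least $c2^{k(d-1)}$ edges of $\partial U$. Hence $U_k$ has at most $n_k:=\lfloor C_1n2^{-k(d-1)}\rfloor$ faces, for some $C_1(d)\geq1$. Let $k_*$ be the last $k$ with $n_k\geq1$. Then $U_{k_*+1}=\emptyset$ and $2^{k_*}\leq Cn^{1/(d-1)}$.

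We now count the possible $U_k$ for $k\leq k_*$. The set is determined by its faces. In each face, mark an endpoint of an edge of $\partial U$. The mark determines the face up to $2d$ choices. Walk around a spanning tree of the connected set that contains $\partial U$, starting at $y_0=x$. This lists the marks as $y_1,\dots,y_{n_k}$, with repetitions allowed, so that $\sum_i\|y_i-y_{i-1}\|_1\leq Cn$. The number of such lists is at most
\[
2^{dn_k}\binom{Cn+dn_k}{dn_k}\leq\exp(C(k+1)n_k)\,.
\]
Since $d\geq3$, there are thus at most $\exp(C(k+1)n4^{-k})$ possible pairs $(U_k,U_{k+1})$.

Set $a_k=\frac1{13}\delta n\,(2^{-k/4}+2^{-(k_*-k)/4})$, so that $\sum_{k=0}^{k_*}a_k\leq\delta n$. For a fixed pair, \eqref{eq:subgaussian} and~\eqref{eq:increment} give
\[
\P(\Delta_{U_k}-\Delta_{U_{k+1}}>a_k)\leq\exp\Big(-\frac{c\delta^2n}{\epsilon^2}\big(2^{-3k/2}+2^{-k_*}2^{(k_*-k)/2}\big)\Big)\,.
\]
If $\epsilon/\delta$ is small, the term $2^{-3k/2}$ pays for the union bound over pairs. As $n2^{-k_*}\geq cn^\alpha$, what remains sums over $k$ to at most $C\exp(-c\delta^2n^\alpha/\epsilon^2)$. Outside these events,
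\[
\Delta_U=\sum_{k=0}^{k_*}(\Delta_{U_k}-\Delta_{U_{k+1}})\leq\delta n\qquad\text{for all }U\in\cU_n\,.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:peierls}}}]
Suppose that $\Gamma=\partial U$ is contained in $\partial A(\sigma)$ for some $\sigma\in\Omega_V$. Then $\one_U$ is constant on the infinite connected set $\Z^d\setminus V$, so $U\subset V$. The map $\sigma\mapsto\sigma^U$ is injective and deletes $\Gamma$ from $\partial A(\sigma)$. If the field is flipped on $U$ as well, the field energy is unchanged. Therefore
\begin{equation}\label{eq:DZ}
\mu_V(\Gamma\subset\partial A(\sigma))\leq\exp\Big(-2\beta\sum_{e\in\Gamma}J_e+\beta\Delta_U\Big)\,.
\end{equation}
By Fact~\ref{fact:cuts}(c), $\cF(x,m)$ has at most $e^{Cn}$ members of size $n$.

For random couplings, $\Delta_U=0$ and the right side of~\eqref{eq:DZ} has mean $q^{|\Gamma|}$. Summing over $\Gamma$ gives~\eqref{eq:peierls-bond} when $q_0$ is small.

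For the RFIM, a member of $\cF(x,m)$ of size $n$ has its interior in $\cU_{Kn}$. Apply Lemma~\ref{lem:chain} to $\cU_{Kn}$ with $\delta=1/K$, and sum over $n\geq m$. Except with probability $C\exp(-cm^\alpha/\epsilon^2)$, we get $\Delta_{I(\Gamma)}\leq|\Gamma|$ for all $\Gamma\in\cF(x,m)$. In that case $\mu_V(\cL(x,m))\leq\sum_{n\geq m}e^{Cn-\beta n}$, which is at most $e^{-\beta m/2}$ when $\beta_0$ is large.
\end{proof}

\subsection{Disagreement clusters and droplets}
The upper bounds use the event $\cL(x,m)$ through the following lemma.

\begin{lemma}\label{lem:pair}
Let $\sigma,\sigma'$ have finitely many minus spins, let $S$ be a component of $\{y:\sigma_y\neq\sigma_y'\}$, and let $x\in S$. If neither configuration is in $\cL(x,m)$, then $|S|\leq(2m)^{d/(d-1)}$ and $S$ has $\ell^\infty$-diameter less than $4m$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:cuts}(d), $S\subset I(\gamma)$ for a component $\gamma$ of $\partial S$. We have $\partial S\subset\partial A(\sigma)\cup\partial A(\sigma')$. Let $\Sigma$ be the component of this union that contains $\gamma$. The sets $\Sigma\cap\partial A(\sigma)$ and $\Sigma\cap\partial A(\sigma')$ are unions of contours, hence cuts. One of them, say $\Gamma$, has at least $|\Sigma|/2$ edges.

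Adding to $\Sigma$ a path from $x$ to $\gamma$ gives a connected set of at most $3|\Sigma|\leq6|\Gamma|$ edges. The hypothesis then forces $|\Gamma|<m$. Thus $|\gamma|<2m$, and Fact~\ref{fact:cuts}(b) concludes the proof.
\end{proof}

\begin{corollary}\label{cor:boundary}
For integers $m\geq1$ and $n>4m$,
\[
\mu_{\Lambda_{4m}}(\sigma_0)-\mu_{\Lambda_n}(\sigma_0)\leq2\mu_{\Lambda_{4m}}(\cL(0,m))+2\mu_{\Lambda_n}(\cL(0,m))\,.
\]
\end{corollary}

\begin{proof}
Sample $\sigma$ and $\sigma'$ independently from the two measures. Let $S$ be the disagreement component of the origin, which is empty if $\sigma_0=\sigma_0'$. On $\{S\subset\Lambda_{4m}\}$, exchanging the samples on $S$ is an involution. It preserves probabilities by~\eqref{eq:swap}, and it reverses the sign of $\sigma_0-\sigma_0'$. So this event contributes nothing to the mean of $\sigma_0-\sigma_0'$. Lemma~\ref{lem:pair} bounds the probability of its complement.
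\end{proof}

For the lower bounds, let $B$ be a cube with $R$ sites per side, and let $Y(\sigma)=|A(\sigma)\cap B|$. Set
\begin{equation}\label{eq:constants}
\lambda_*=8d+8\,,\qquad r=\frac{R}{40\lambda_*}\,.
\end{equation}

\begin{lemma}\label{lem:volume}
Let $x$ be a corner of $B$, and let $K$ and $R$ be large enough in terms of $d$. If $A(\sigma)$ is finite and $Y(\sigma)\geq r^d$, then $\sigma\in\cL(x,r^{d-1}/10)$.
\end{lemma}

\begin{proof}
Consider the contours $\gamma$ whose interiors meet $B$. Their interiors cover $A(\sigma)\cap B$. For each of them, choose a site $z_\gamma\in I(\gamma)\cap B$ and a path of at most $2|\gamma|$ edges from $z_\gamma$ to $\gamma$. Call $\gamma$ \emph{long} if $|\gamma|\geq r$, and \emph{short} otherwise.

Suppose first that the interiors of the long contours cover at least $r^d/2$ sites. Let $\Gamma$ be the union of the long contours. Then $r^d/2\leq\sum|\gamma|^{d/(d-1)}\leq|\Gamma|^{d/(d-1)}$, so $|\Gamma|\geq r^{d-1}/2$. Joining $z_\gamma$ to $x$ takes at most $dR\leq C|\gamma|$ edges. Hence $\Gamma\in\cF(x,r^{d-1}/10)$ if $K$ is large.

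Otherwise, the interiors of the short contours cover at least $r^d/2$ sites. Let $\Gamma_j$ be the union of the short contours with $2^j\leq|\gamma|<2^{j+1}$. Their interiors cover at most $2^{(j+1)/2}|\Gamma_j|$ sites, since $d\geq3$. As $\sum_{j\geq0}2^{-j}2^{(j+1)/2}<5$, some $j$ with $2^j\leq r$ satisfies
\[
|\Gamma_j|\geq2^{-j}r^d/10\geq r^{d-1}/10\,.
\]
Any $k\geq1$ sites of $B$ can be connected to $x$ with $CRk^{(d-1)/d}$ edges. Indeed, take the grid of lines in $B$ through $x$ with mesh $\lceil Rk^{-1/d}\rceil$, and attach each site to it. There are $k\leq2^{-j}|\Gamma_j|$ sites $z_\gamma$ associated with $\Gamma_j$, and
\[
Rk^{(d-1)/d}\leq|\Gamma_j|\,R\,\big(2^{j(d-1)}|\Gamma_j|\big)^{-1/d}\leq|\Gamma_j|\,R\,(r^d/10)^{-1/d}\leq C|\Gamma_j|\,.
\]
Hence $\Gamma_j\in\cF(x,r^{d-1}/10)$ if $K$ is large.
\end{proof}

\begin{proposition}\label{prop:droplet}
Consider the RFIM with $\beta\geq\beta_0$ and $0<\epsilon\leq\epsilon_0$. Let $\pi$ be either $\mu$, or $\mu_{\Lambda_n}$ with $B\subset\Lambda_n$. With $\P$-probability tending to $1$ as $R\to\infty$, uniformly in $n$ and in the position of $B$,
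\begin{equation}\label{eq:droplet}
\pi(Y\geq r^d)\leq e^{-\beta r^{d-1}/20}\qquad\text{and}\qquad\pi(Y\geq R^d/2)\geq\tfrac12e^{-(4d+1)\beta R^{d-1}}\,.
\end{equation}
\end{proposition}

\begin{proof}
Take $\pi=\mu_V$ with $V=\Lambda_n$. The first bound follows from Lemma~\ref{lem:volume} and~\eqref{eq:peierls-field}. For the second, flip both the spins and the field in $B$. This changes $|\partial A(\sigma)|$ by at most $|\partial B|=2dR^{d-1}$, so
\[
\mu_V^h(Y\geq R^d/2)\geq e^{-4d\beta R^{d-1}+\beta\Delta_B}\,\mu_V^{h^B}(Y\leq R^d/2)\,.
\]
Since $h^B$ has the same law as $h$, the first bound shows that the last factor is at least $1/2$ with probability $1-o(1)$. By~\eqref{eq:subgaussian}, $\P(\Delta_B<-R^{d-1})\leq\exp(-R^{d-2}/(8\epsilon^2))$, which tends to $0$.

Finally, $\mu$ satisfies~\eqref{eq:droplet} whenever infinitely many of the $\mu_{\Lambda_n}$ do. The case $\pi=\mu$ thus follows from Fatou's lemma.
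\end{proof}

\section{Relaxation from the all-plus state}

This section proves all the upper bounds.

\subsection{A canonical paths estimate for typical pairs}
The standard canonical paths bound, used in~\cite{Ma,GL}, is exponential in the cut-width of the domain. We replace that by the cut-width of a disagreement cluster, at the price of an additive error.

\begin{lemma}\label{lem:cutwidth}
Every finite $S\subset\Z^d$ can be ordered so that each initial segment is joined to the rest of $S$ by at most $C|S|^{(d-1)/d}$ edges.
\end{lemma}

\begin{proof}
Let $\ell=\lceil|S|^{1/d}\rceil$ and tile $\Z^d$ by cubes of side $\ell$. By averaging over shifts, we can arrange that at most $d|S|/\ell$ edges within $S$ join different cubes. List $S$ one cube at a time, lexicographically within each cube. An initial segment splits at most one cube. In that cube it cuts at most one edge on each of the $d\ell^{d-1}$ coordinate lines.
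\end{proof}

\begin{proposition}\label{prop:paths}
Let $V$ be finite and $m\geq1$, and put
\[
\delta_V(m)=\sum_{x\in V}\mu_V(\cL(x,m))\,,\qquad T=\kappa_V^{-1}|V|e^{C\beta m}\,.
\]
Then every $f:\Omega_V\to\mathbb R$, with $\osc f=\max f-\min f$, satisfies
\begin{equation}\label{eq:decay}
\Var_{\mu_V}(P_t^Vf)\leq\big(e^{-2t/T}+\delta_V(m)\big)(\osc f)^2\,.
\end{equation}
\end{proposition}

\begin{proof}
Call a pair $(\sigma,\sigma')$ \emph{typical} if every component of its disagreement set $D$ has at most $(2m)^{d/(d-1)}$ sites. By Lemma~\ref{lem:pair}, two independent samples of $\mu_V$ fail to be typical with probability at most $2\delta_V(m)$.

For a typical pair, list $D$ one component at a time, ordering each component by Lemma~\ref{lem:cutwidth}. Choose the list as a function of $D$ alone. Let $F_x$ be the set of sites that precede $x$. Then $e(F_x,D\setminus F_x)\leq Cm$. Flipping the sites in order leads from $\sigma$ to $\sigma'$, so
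\[
(f(\sigma)-f(\sigma'))^2\leq|V|\sum_{x\in D}\big(\nabla_xf(\sigma^{F_x})\big)^2\,.
\]
For fixed $x$, the map $(\sigma,\sigma')\mapsto(\sigma^{F_x},(\sigma')^{F_x})$ preserves $D$. It is therefore an involution on the typical pairs with $x\in D$. By~\eqref{eq:swap}, it changes probabilities by a factor of at most $e^{C\beta m}$. Hence
\[
\sum_{(\sigma,\sigma')\text{ typical}}\mu_V(\sigma)\mu_V(\sigma')(f(\sigma)-f(\sigma'))^2\leq|V|e^{C\beta m}\sum_{x\in V}\mu_V\big((\nabla_xf)^2\big)\,.
\]
Together with~\eqref{eq:dirichlet}, this gives the weak Poincar\'e inequality
\[
\Var_{\mu_V}(f)\leq T\,\cE_V(f)+\delta_V(m)(\osc f)^2\,.
\]
Apply it to $P_t^Vf$, whose oscillation is at most $\osc f$. Since $\frac{d}{dt}\Var_{\mu_V}(P_t^Vf)=-2\cE_V(P_t^Vf)$, Gr\"onwall's lemma yields~\eqref{eq:decay}.
\end{proof}

\subsection{The censored sweep}

\subsection*{Sketch of proof}
Proposition~\ref{prop:paths} is useful only for initial laws of moderate density, and the all-plus state has exponentially large density. As in~\cite{GL}, we censor the dynamics so that a front moves across the box. Ahead of the front, the spins are frozen at plus. Behind it, they are close to equilibrium with plus boundary. Advancing the front by one site changes the equilibrium by a moderate density, so the proposition applies at every step.

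\medskip
Let $N=|\Lambda_n|$ and $\kappa=\kappa_{\Lambda_n}$. List $\Lambda_n$ lexicographically as $x_1,\dots,x_N$, and put $V_j=\{x_1,\dots,x_j\}$. Each $V_j$ is admissible, since from any site of $\Lambda_n\setminus V_j$ one can leave $\Lambda_n$ in the positive first coordinate direction without meeting $V_j$.

\begin{proposition}\label{prop:sweep}
For all $n,m\geq1$ and $t\geq\kappa^{-1}N^2e^{C\beta m}$,
\begin{equation}\label{eq:sweep}
\|P_t^{\Lambda_n}(+,\cdot)-\mu_{\Lambda_n}\|_\tv\leq\frac1\kappa\sum_{j=1}^N\Big(e^{-\beta m}+\delta_{V_j}(m)^{1/2}\Big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $T$ be as in Proposition~\ref{prop:paths} for $V=\Lambda_n$, and let $s=\beta mT$. During $[(j-1)s,js)$, keep only the updates in $V_j$. Let $\nu_j$ be the law at time $js$. The spins outside $V_j$ have not yet been updated, so $\nu_j=\nu_{j-1}P_s^{V_j}$. Also $\nu_0=\mu_\emptyset$ is the point mass at all-plus.

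We have $\mu_{V_{j-1}}=\mu_{V_j}(\cdot\mid\sigma_{x_j}=+1)$. Its density $g_j$ with respect to $\mu_{V_j}$ thus takes values in $[0,1/\kappa]$. By reversibility and~\eqref{eq:decay},
\[
\|\mu_{V_{j-1}}P_s^{V_j}-\mu_{V_j}\|_\tv\leq\Var_{\mu_{V_j}}(P_s^{V_j}g_j)^{1/2}\leq\kappa^{-1}\big(e^{-\beta m}+\delta_{V_j}(m)^{1/2}\big)\,.
\]
Markov kernels contract total variation, so $\|\nu_N-\mu_{\Lambda_n}\|_\tv$ is at most the sum of these errors. Theorem~\ref{thm:censor} now gives~\eqref{eq:sweep} at time $Ns$, and hence at all later times.
\end{proof}

\subsection{Random fields and random couplings}
By monotonicity, for every integer $m\geq1$,
\begin{equation}\label{eq:localize}
\cM(t)\leq2\|P_t^{\Lambda_{4m}}(+,\cdot)-\mu_{\Lambda_{4m}}\|_\tv+\big(\mu_{\Lambda_{4m}}(\sigma_0)-\mu(\sigma_0)\big)\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of the upper bounds in Theorems~\ref{thm:1} and~\ref{thm:2}}}]
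Let $m\geq C_2\log N$, where $C_2(d)$ is so large that $2e^{4d\beta}N^2\leq e^{\beta m/50}$. Consider the event that
\[
\epsilon|h_x|\leq m/100\quad\text{and}\quad\mu_{V_j}(\cL(x,m))\leq e^{-\beta m/2}\qquad\text{for all }x\in\Lambda_n,\ j\leq N\,.
\]
By~\eqref{eq:peierls-field} and a Gaussian tail bound, it fails with probability at most $CN^2\exp(-cm^\alpha/\epsilon^2)$. On this event $\kappa^{-1}N^2\leq e^{\beta m/25}$. Proposition~\ref{prop:sweep} then gives, for some $C_3(d)$ and all $t\geq e^{C_3\beta m}$,
\begin{equation}\label{eq:tv}
\|P_t^{\Lambda_n}(+,\cdot)-\mu_{\Lambda_n}\|_\tv\leq\kappa^{-1}N^2e^{-\beta m/4}\leq e^{-\beta m/5}\,.
\end{equation}

For Theorem~\ref{thm:2}, take $m=\lceil(C_4\epsilon^2\log n)^{1/\alpha}\rceil$ with $C_4(d)$ large. Since $1/\alpha>1$, we have $m\geq C_2\log N$ for large $n$, and the failure probability tends to $0$. Thus $\log\tplus(n)\leq C_3\beta m$ with probability $1-o(1)$.

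For Theorem~\ref{thm:1}, take $n=4m$ with $m$ a large integer. For each $n'>4m$, Corollary~\ref{cor:boundary} and~\eqref{eq:peierls-field} show that
\[
\mu_{\Lambda_{4m}}(\sigma_0)-\mu_{\Lambda_{n'}}(\sigma_0)\leq4e^{-\beta m/2}
\]
except with probability $C\exp(-cm^\alpha/\epsilon^2)$. The left side increases with $n'$, so the same statement holds with $\mu$ in place of $\mu_{\Lambda_{n'}}$. Combining this with~\eqref{eq:localize} and~\eqref{eq:tv},
\begin{equation}\label{eq:final-upper}
\P\big(\cM(t)>6e^{-\beta m/5}\text{ for some }t\geq e^{C_3\beta m}\big)\leq Cm^{2d}\exp(-cm^\alpha/\epsilon^2)\,.
\end{equation}
Choose $m=\lfloor\log t/(C_3\beta)\rfloor$. Since $\cM\leq2$ and $\alpha<1$, we obtain the stated bound on $\E\,\cM(t)$ for large $t$. The right side of~\eqref{eq:final-upper} is summable in $m$, so the almost sure bound follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:3}}}]
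Here $\kappa^{-1}=2e^{4d\beta}$. Also $q\geq e^{-2\beta}$, so $\theta\leq2$, and $\beta\geq1$ when $q_0$ is small. Take expectations in~\eqref{eq:sweep} and use~\eqref{eq:peierls-bond} with Jensen's inequality. For $t\geq2e^{4d\beta}N^2e^{C\beta m}$, this gives
\begin{equation}\label{eq:bond-tv}
\E\,\|P_t^{\Lambda_n}(+,\cdot)-\mu_{\Lambda_n}\|_\tv\leq2e^{4d\beta}N^2q^{m/4}\,.
\end{equation}
With $m=\lceil12d\log n/\log(1/q)\rceil$, the right side tends to $0$. The time required is at most $n^{C/\theta}$ for large $n$, which proves the bound on $\tplus(n)$.

Next take $n=4m$. By Corollary~\ref{cor:boundary} and~\eqref{eq:peierls-bond}, the last term in~\eqref{eq:localize} has mean at most $4q^{m/2}$. With~\eqref{eq:bond-tv}, we get $2\,\E\,\cM(t)\leq q^{m/5}$ for all large $m$ and $t\geq e^{C\beta m}$. Choosing $m=\lfloor\log t/(C\beta)\rfloor$ completes the proof.
\end{proof}

\section{Slow relaxation from phase-symmetric regions}

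We return to the RFIM. We lower the field slightly in the cube $B$, until a minus droplet competes with the plus phase, and then estimate how often such a field occurs by chance. Recall~\eqref{eq:constants}, and set
\[
\varphi=\frac{\one_B}{2\epsilon R}\,,\qquad s^2=\|\lambda_*\varphi\|_2^2=\frac{\lambda_*^2R^{d-2}}{4\epsilon^2}\,.
\]
For $0\leq\lambda\leq\lambda_*$, the law of $h-\lambda\varphi$ has a density $\ell_\lambda$ with respect to $\P$. This density depends only on the field in $B$, and
\begin{equation}\label{eq:CM}
\E\,\ell_\lambda^2\leq e^{s^2}\,.
\end{equation}

Let $\pi$ be as in Proposition~\ref{prop:droplet}, and let $\pi_\lambda$ be the corresponding measure in the field $h-\lambda\varphi$. Then
\begin{equation}\label{eq:tilt}
d\pi_\lambda\propto e^{\beta\lambda Y/R}\,d\pi\,.
\end{equation}
Our bottleneck is the increasing event $\cA=\{Y<u\}$, where $u=\lceil r^d\rceil$. Put
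\[
t_R=e^{\beta r^{d-1}/100}\,,\qquad\rho_R=R^d/t_R\,.
\]

\begin{proposition}\label{prop:bottleneck}
Suppose that $R$ is large and that~\eqref{eq:droplet} holds. Then $\pi_0(\cA)\geq3/4$ and $\pi_{\lambda_*}(\cA)\leq1/4$. Moreover, for all $0\leq\lambda\leq\lambda_*$ and $t\leq t_R$, the Glauber dynamics $(X_t)$ in the field $h-\lambda\varphi$, started from $\pi_\lambda$, satisfies
\begin{equation}\label{eq:exit}
\Pr(X_0\in\cA,\ X_t\notin\cA)\leq\rho_R\,\pi_\lambda(\cA)\,.
\end{equation}
\end{proposition}

\begin{proof}
The bound on $\pi_0(\cA)$ is immediate from~\eqref{eq:droplet}. Note that $\lambda_*r^d/R=r^{d-1}/40$ and $\lambda_*/2-(4d+1)=3$. By~\eqref{eq:droplet} and~\eqref{eq:tilt},
\[
\pi_{\lambda_*}(\cA)\leq\frac{e^{\beta r^{d-1}/40}}{e^{\beta\lambda_*R^{d-1}/2}\,\pi(Y\geq R^d/2)}\leq2e^{-2\beta R^{d-1}}\,.
\]
In the same way, for $0\leq\lambda\leq\lambda_*$ and $R$ large,
\[
\frac{\pi_\lambda(Y=u)}{\pi_\lambda(\cA)}\leq\frac{e^{\beta\lambda_*u/R}\,\pi(Y\geq r^d)}{\pi(\cA)}\leq2e^{\beta\lambda_*/R-\beta r^{d-1}/40}\leq t_R^{-2}\,.
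\]
By reversibility, the left side of~\eqref{eq:exit} equals $\Pr(X_0\notin\cA,\ X_t\in\cA)$. The process can enter $\cA$ only through an update in $B$ made while $Y=u$. The expected number of such updates up to time $t$ is $tR^d\pi_\lambda(Y=u)$, which is at most $\rho_R\,\pi_\lambda(\cA)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of the lower bound in Theorem~\ref{thm:2}}}]
Take $\pi=\mu_{\Lambda_n}$ and
\[
R=\big\lfloor(4\epsilon^2\lambda_*^{-2}\log n)^{1/(d-2)}\big\rfloor\,,
\]
so that $R\to\infty$ and $e^{s^2}\leq n$. Suppose that~\eqref{eq:droplet} holds, and run the dynamics in the field $h-\lambda_*\varphi$. By~\eqref{eq:exit}, the chain started from $\pi_{\lambda_*}(\cdot\mid\cA)$ lies in $\cA$ at any given time $t\leq t_R$ with probability at least $1-\rho_R$. Since $\cA$ is increasing, the same is true from all-plus. As $\pi_{\lambda_*}(\cA)\leq1/4$ and $\rho_R\to0$, this field has $\tplus(n)\geq t_R$.

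Now place $k=\lfloor n/R\rfloor^d$ disjoint translates $B_1,\dots,B_k$ of $B$ in $\Lambda_n$. Let $\mathbb Q$ be the law of the field when the shift $-\lambda_*\varphi$ is applied in a uniformly chosen $B_i$. By Proposition~\ref{prop:droplet} and the previous paragraph, $\mathbb Q(\tplus(n)\geq t_R)\to1$.

The density $d\mathbb Q/d\P$ is the average of $k$ independent copies of $\ell_{\lambda_*}$. By~\eqref{eq:CM}, its variance is at most $n/k$, which tends to $0$. Hence $\|\mathbb Q-\P\|_\tv\to0$. With $\P$-probability tending to $1$, we conclude that
\[
\log\tplus(n)\geq\beta r^{d-1}/100\geq c\beta(\epsilon^2\log n)^{\frac{d-1}{d-2}}\,.\qedhere
\]
\end{proof}

The autocorrelation needs more, because both sides of the bottleneck must carry weight in equilibrium. We obtain this by integrating over the size of the shift.

\begin{proof}[\textbf{\emph{Proof of the lower bound in Theorem~\ref{thm:1}}}]
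Take $\pi=\mu$. Given a large $t$, let $R$ be the smallest integer with $t_R\geq t$, so that $R^{d-1}\leq C\beta^{-1}\log t$. Define
\[
G(h)=\Var_\mu(P_tY)^{1/2}\,,
\]
where both $\mu$ and $P_t$ are taken in the field $h$. Since $Y=\frac12\sum_{x\in B}(1-\sigma_x)$, the Cauchy--Schwarz inequality and translation invariance of the disorder give
\begin{equation}\label{eq:G}
\E\,G^2\leq R^{2d}\,\E\,\cC(2t)\leq R^{2d}\,\E\,\cC(t)\,.
\end{equation}

Suppose that~\eqref{eq:droplet} holds. Fix $\lambda\in[0,\lambda_*]$, and let $P_t^\lambda$ be the semigroup in the field $h-\lambda\varphi$. By~\eqref{eq:exit} and reversibility, $\|\one_\cA-P_t^\lambda\one_\cA\|_{L^1(\pi_\lambda)}\leq2\rho_R$. As $P_t^\lambda$ is self-adjoint and $0\leq Y\leq R^d$,
\[
|\Cov_{\pi_\lambda}(Y,\one_\cA)|\leq|\Cov_{\pi_\lambda}(P_t^\lambda Y,\one_\cA)|+2R^d\rho_R\leq G(h-\lambda\varphi)+2R^d\rho_R\,.
\]
By~\eqref{eq:tilt}, $\frac{d}{d\lambda}\pi_\lambda(\cA)=\frac\beta R\Cov_{\pi_\lambda}(Y,\one_\cA)$. Proposition~\ref{prop:bottleneck} therefore yields
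\[
\frac12\leq\pi_0(\cA)-\pi_{\lambda_*}(\cA)\leq\frac\beta R\int_0^{\lambda_*}\big(G(h-\lambda\varphi)+2R^d\rho_R\big)\,d\lambda\,.
\]
Since $R^d\rho_R\to0$, this implies $\int_0^{\lambda_*}G(h-\lambda\varphi)\,d\lambda\geq2\lambda_*$ for large $R$.

The event~\eqref{eq:droplet} has probability at least $1/2$ for large $R$, and $G\geq0$. Hence some deterministic $\lambda\in[0,\lambda_*]$ satisfies $\E\,G(h-\lambda\varphi)\geq1$. By~\eqref{eq:CM} and~\eqref{eq:G},
\[
1\leq\big(\E[\ell_\lambda G]\big)^2\leq e^{s^2}\,\E\,G^2\leq e^{s^2}R^{2d}\,\E\,\cC(t)\,.
\]
Finally, $s^2+2d\log R\leq C\epsilon^{-2}R^{d-2}\leq C\epsilon^{-2}(\beta^{-1}\log t)^\alpha$, which is the desired bound.
\end{proof}

\end{document}
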